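\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\wY}{\widetilde{Y}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\oT}{\overline{T}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
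\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Fano threefolds in positive characteristic]{Rationality of Fano threefolds\\in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth Fano threefolds over an algebraically closed field of characteristic $p>0$ are rational. For every $p$, the irrational ones are exactly the members of the seventeen families whose general complex member is irrational. The main step is to show that if a smooth projective rational threefold lifts to characteristic $0$, then all complex deformations of the lift admit a decomposition of the diagonal. This rests on a divisibility property of Gromov--Witten invariants, which we carry over to blow-ups along non-liftable curves by $\ell$-adic approximation.
\end{abstract}

\maketitle

\section*{Introduction}

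Let $k$ be an algebraically closed field of characteristic $p>0$. A \emph{Fano threefold} is a smooth projective variety of dimension $3$ with ample anticanonical bundle. The complex Fano threefolds form $105$ deformation families, for which we use the standard numbering (see \cite[Chapter 12]{IP}, \cite{MM}). Kawakami and Tanaka \cite{KT} have shown that every Fano threefold $X$ over $k$ lifts to the ring of Witt vectors $W(k)$, and Tanaka \cite{Tanaka} that one again obtains $105$ families. We say that $X$ \emph{belongs} to a family if the geometric generic fibre of a lift does.

Our main result solves the rationality problem for these varieties.

\begin{thmintro}[Theorem \ref{thfano}]
\label{A}
A Fano threefold over $k$ is irrational if and only if it belongs to one of the seventeen families
\begin{equation}
\label{list}
\tag{$*$}
\begin{gathered}
1.1,\ 1.2,\ 1.3,\ 1.4,\ 1.5,\ 1.7,\ 1.11,\ 1.12,\ 1.13,\\
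2.1,\ 2.2,\ 2.3,\ 2.5,\ 2.6,\ 2.8,\ 2.11,\ 3.1.
\end{gathered}
\end{equation}
\end{thmintro}

There is no restriction on $p$ and no generality assumption. For instance, smooth sextic double solids, quartic threefolds, intersections of a quadric and a cubic in $\bP^5$, Gushel--Mukai threefolds (ordinary or special), double Veronese cones and quartic double solids are never rational over $\overline{\mathbf F}_2$.

\medskip

Over $\C$, the study of the families \eqref{list} goes back to Clemens and Griffiths \cite{CG} and to Iskovskikh and Manin \cite{IM}. Intermediate Jacobians show that the general member of each family is irrational (see \cite{Beauville} and the survey \cite{Zhang}). Reaching all smooth members is harder, and classical methods have not achieved it for the families $1.3$ and $1.5$. Quantum cohomology has recently provided deformation-invariant obstructions \cite{KKPY}, which apply for example to ordinary Gushel--Mukai threefolds \cite{CCKKM}. They rely on weak factorization and on Iritani's blow-up theorem \cite{Iritani}, both established in characteristic $0$.

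Fewer cases have been treated in positive characteristic. For $p\neq 2$, Prym varieties were used by Murre \cite{Murre} for cubic threefolds, and by Beauville \cite{Beauville} for conic bundles over $\bP^2$ and intersections of three quadrics. Ciurca \cite{Ciurca} dealt with cubic threefolds for $p=2$, and Kanemitsu and Tanaka \cite{KaTa} deduced the case of the family $1.7$.

\medskip

We treat all families at once. The \emph{torsion order} $\Tor(Y)$ of a smooth projective rationally connected complex variety $Y$ is the order, in $\CH_0(Y_{\C(Y)})$, of the difference between the generic point and a closed point (see \cite{CL}). It is a birational invariant, equal to $1$ exactly when $Y$ admits an integral decomposition of the diagonal. Following Voisin \cite{Voisin}, Hassett and Tschinkel \cite{HT} and Engel, de Gaay Fortman and Schreieder \cite{EGFS} have shown that it is not $1$ for the very general complex members of the families \eqref{list}.

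By itself, this says nothing about special members or about reductions modulo~$p$, since the torsion order may drop under specialization. It does drop to $1$ for some smooth cubic threefolds \cite{VoisinCubic}. We show that rationality of a special fibre nevertheless constrains all the other fibres.

\begin{thmintro}[Theorem \ref{thlift}]
\label{B}
Let $X$ be a smooth projective rational threefold over~$k$. If a smooth projective complex threefold $X'$ is deformation equivalent to the geometric generic fibre of a lift of $X$, then $\Tor(X')=1$.
\end{thmintro}

The link between $X$ and $X'$ is the virtual number $\langle\pt,\pt\rangle_\beta$ of rational curves of class $\beta$ through two points.

\begin{thmintro}[Theorem \ref{thdiv}]
\label{Cintro}
For every smooth projective rationally connected complex threefold $Y$ and every curve class $\beta$, the number $\langle\pt,\pt\rangle_\beta$ is an integer divisible by $\Tor(Y)$.
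\end{thmintro}

Integrality alone is known from symplectic geometry \cite{RT}. For divisibility, one needs an algebraic cycle with integer coefficients on the coarse moduli space of stable maps. We obtain it by rounding down the Chern roots of an obstruction bundle, an algebraic counterpart of the integral Euler cycles of Fukaya and Ono \cite{FO} and of Bai and Xu \cite{BX}.

Here is how Theorem \ref{B} follows. Some iterated blow-up of $X$ has a birational morphism to $\bP^3$, and lines give it an invariant $\langle\pt,\pt\rangle_\beta=1$. If the centres could be deformed to $X'$, Theorem \ref{Cintro} would conclude the proof. In general they cannot. We prove instead that the invariants of an iterated blow-up are sums of $\ell$-adically continuous functions of the classes of the centres, and we approximate these classes by classes of curves over $\C$.

That the invariants of a blow-up are determined by those of the variety and of the centre is known over $\C$ \cite{HLR,Fan,Iritani}. We need a recursion that is valid in all characteristics and whose coefficients we control. It combines localization on the deformation to the normal cone, which is also Iritani's tool, with a use of the WDVV equation modelled on Gathmann's \cite{Gathmann}.

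\medskip

Section \ref{secGW} contains background on Gromov--Witten theory. Theorem \ref{Cintro} is proved in Section \ref{secdiv}. Section \ref{secblow} studies iterated blow-ups. Theorems \ref{B} and \ref{A} are deduced in Section \ref{secrat}.

\subsection*{Notation and conventions}

A \emph{threefold} is a smooth projective connected variety of dimension $3$ over an algebraically closed field. Classes of curves on $Y$ are taken in $N_1(Y):=\Hom(\Pic(Y),\Z)$, and we write $\kappa(\beta):=-K_Y\cdot\beta$. Cohomology is \'etale cohomology, with coefficients in $\Q_{\ell'}$ for some prime $\ell'\neq p$. The letter $\ell$ denotes an arbitrary prime, possibly equal to $p$.

A \emph{lift} of $X$ is a smooth projective scheme with special fibre $X$ over a complete discrete valuation ring of characteristic $0$ with residue field $k$. \emph{Deformation equivalence} in characteristic $0$ is generated by being geometric fibres of one smooth projective family over a connected $\Q$-scheme of finite type.

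\section{Gromov--Witten invariants}
\label{secGW}

We review the part of the genus $0$ theory that will be used, over an algebraically closed field of any characteristic.

\subsection{Virtual classes}
\label{parvir}

Let $Y$ be a smooth projective variety. The stack $M_n(Y,\beta)$ of $n$-pointed stable maps $u:C\to Y$ of genus $0$ and class $\beta$ is a proper quotient stack with finite stabilizers. It need not be Deligne--Mumford in characteristic $p$, but Poma \cite{Poma} has constructed its virtual class and verified the usual axioms, among which are the following.
\begin{enumerate}[(a)]
\item If $\beta\neq0$, then $[M_n(Y,\beta)]^{\vir}$ is the flat pull-back of $[M_0(Y,\beta)]^{\vir}$. For a threefold it has dimension $\kappa(\beta)+n$, and it therefore vanishes if $\kappa(\beta)<0$.
\item The Gysin pull-back of the virtual class to the boundary stratum indexed by a tree is a sum over the distributions of $\beta$ among the vertices. Each summand is the product of the virtual classes of the vertices, pulled back by one diagonal of $Y$ for each edge.
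\item The invariants are constant in smooth projective families, including those of mixed characteristic.
\end{enumerate}

Suppose that $Y$ is embedded in a product $G$ of Grassmannians. Then $M:=M_n(Y,\beta)$ is a closed substack of a smooth stack $T$ of stable maps to $G$. Its normal cone embeds in the vector bundle $V$ on $M$ with fibres $H^0(C,u^*N_{Y/G})$. Given $S\to T$, one may intersect the normal cone of $S\times_TM$ in $S$ with the zero section of $V$. This \emph{virtual pull-back} commutes with proper push-forwards and Gysin pull-backs, and sends $[T]$ to $[M]^{\vir}$ (see \cite{Manolache}, \cite[Appendix B]{Poma}).

\subsection{Tautological integrals}
\label{partaut}

Let $Y$ be a threefold such that
\begin{equation}
\label{hyp}
H^1(Y)=0\text{ and }H^2(Y)\text{ is spanned by classes of divisors.}
\end{equation}
The ring $A^*(Y):=\Q\oplus\Pic(Y)_\Q\oplus N_1(Y)_\Q\oplus\Q\,\pt$ is then a $\Q$-form of the even cohomology of $Y$. All our insertions lie in $A^*(Y)$.

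We will often split an integral along the edges of a tree by K\"unneth decompositions of diagonals. Odd classes can be ignored in doing so. Indeed, if some edges carry odd classes, then some vertex meets exactly one of these edges, and the integral at this vertex vanishes for parity reasons.

A \emph{primary invariant} is a number $\langle\gamma_1,\dots,\gamma_n\rangle_\beta$ with $\beta\neq0$, $n\geq 0$, and all $\gamma_i$ of codimension $2$ or $3$. It vanishes unless
\begin{equation}
\label{dim}
\textstyle\sum_i(\codim\gamma_i-1)=\kappa(\beta).
\end{equation}
Fix a line bundle $L$ on $Y$. A \emph{tautological integral} is the integral over $[M_n(Y,\beta)]^{\vir}$ of a monomial in the classes $\mathrm{ev}_i^*\gamma$, $\psi_i$ and $\mathrm{ch}_j(\mathrm R\Gamma(C,u^*L))$. We regard both as functions of $\beta$. Choose $D\in\Pic(Y)\otimes\Q_\ell$ with $\Q$-linearly independent coordinates, so that $D\cdot\beta\neq0$ for all $\beta\neq 0$.

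\begin{lem}
\label{lemprimary}
Every tautological integral is obtained from primary invariants by finitely many operations of the following kinds: linear combination, convolution, multiplication by a coordinate of $\beta$, division by $D\cdot\beta$ for $\beta\neq0$, and assignment of the value at $\beta=0$. Given a basis of $\Pic(Y)$ and the coordinates of $L$, the sequence of operations is independent of $Y$, and the constants in it are universal polynomials in the structure constants of $A^*(Y)$.
\end{lem}

\begin{proof}
For $\beta=0$, the moduli space is $\overline M_{0,n}\times Y$ and the integral is explicit. For $\beta\neq0$, the Grothendieck--Riemann--Roch formula for the universal curve replaces one factor $\mathrm{ch}_j$ by $\psi$-classes, an extra marked point and boundary terms, as in \cite{CoGi}. By \S\ref{parvir}~(b), the boundary terms are convolutions. This removes the factors $\mathrm{ch}_j$ one at a time.

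Next, induct on the total power of the $\psi_i$, as in \cite{KM}. The divisor equation for $D$ brings the number of marked points up to at least three, and the topological recursion relation then lowers this power. The string and divisor equations finally remove the insertions of codimension $\leq1$. None of these steps depends on the characteristic.
\end{proof}

\subsection{Localization}
\label{parloc}

Let $Z$ be a smooth connected curve in a threefold $Y$, with normal bundle $N$. Let $\wY$ be the blow-up of $Y$ along $Z$, with exceptional divisor $E$, and let $f$ be the class of a fibre of $E\to Z$.

The group $\Gm$ acts, through $\bP^1$, on the blow-up $W$ of $Y\times\bP^1$ along $Z\times\{0\}$. Its fixed locus consists of the fibre $Y_\infty$ over $\infty$ and of copies of $\wY$ and $Z$ over $0$. Writing $t$ both for the standard character and for its Chern class, their normal bundles are
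\[
t^{-1},\qquad \sO(-E)\otimes t,\qquad (N\otimes t^{-1})\oplus t.
\]
The one-dimensional orbit closures over $0$ are lines of class $f$ that join $\wY$ to $Z$. They are parametrized by $E$.

Consider stable maps to $W$ of degree $0$ over $\bP^1$. The localization formula of Graber and Pandharipande \cite{GP} writes an equivariant integral as a contribution of $Y_\infty$ plus a sum over bipartite trees. The vertices of a tree carry stable maps to $\wY$ or to $Z$, with the usual conventions for unstable vertices. The edges carry covers $x\mapsto x^d$ of the above lines.

\begin{lem}
\label{lemloc}
This formula holds, with the same terms, in characteristic $p$.
\end{lem}

\begin{proof}
Embed $W$ equivariantly in $G=\bP^1\times\bP^N\times\bP(V_0\oplus V_1)$, where $\Gm$ acts trivially on $\bP^N$ and with weight $i$ on $V_i$. Let $T$ be the corresponding stack of stable maps to $G$, which is smooth over $\Z$. In characteristic $0$, the Atiyah--Bott formula expresses $[T]$ as a sum of push-forwards of explicit tautological classes from stacks $F_\Gamma$ indexed by trees. Each $F_\Gamma$ is a fibre product of stacks of stable maps to the fixed components of $G$ and of $\boldsymbol\mu_d$-gerbes over the variety of lines joining $\bP(V_0)$ to $\bP(V_1)$.

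The $F_\Gamma$ are smooth over $\Z$. The tautological classes and the finite morphisms $F_\Gamma\to T$ are defined over $\Z$, and the latter are equivariant for the trivial action on $F_\Gamma$ after an isogeny of $\Gm$. The expression for $[T]$ therefore specializes to characteristic~$p$.

Now apply the virtual pull-back, as in \cite{GP}. Over $F_\Gamma$, the normal cone lies in the weight $0$ part of $V$, and the moving part contributes its Euler class. The normalization sequence of $C$ decomposes both parts into vertex, edge and node terms, whose weights do not depend on the characteristic.
\end{proof}

\section{Two-point invariants and the torsion order}
\label{secdiv}

In this section the ground field is $\C$. We prove the following theorem.

\begin{thm}
\label{thdiv}
Let $Y$ be a rationally connected complex threefold. Then one has $\langle\pt,\pt\rangle_\beta\in\Tor(Y)\,\Z$ for all $\beta\in N_1(Y)$.
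\end{thm}

We may assume that $\kappa(\beta)=4$, and we set $M:=M_2(Y,\beta)$. Embed $Y$ in $\bP^N$. Its normal bundle is globally generated, hence is the pull-back of the tautological quotient bundle $Q$ by a morphism from $Y$ to a Grassmannian $\Gr$. We apply \S\ref{parvir} to the embedding of $Y$ in $G:=\bP^N\times\Gr$, and keep the notation $T$ and $V$.

Let $U$ be the vector bundle on $T$ with fibres $H^0(C,u^*(Q\oplus T_{\Gr}))$. As $N_{Y/G}$ is an extension of $Q|_Y$ by $T_{\Gr}|_Y$, the bundle $V$ is an extension of one summand of $U|_M$ by the other. Finally, choose a class in $\CH^6(G\times G)_\Q$ of degree $1$ on $Y\times Y$, and let $h$ be its pull-back by the evaluation map. Thus $\langle\pt,\pt\rangle_\beta=\deg(h\cap[M]^{\vir})$.

\subsection{Families of stable maps}

The first lemma is the source of divisibility. The second will show that automorphisms do not affect it.

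\begin{lem}
\label{lemcoarse}
Let $S$ be an integral projective variety of dimension $6$ with a morphism to the coarse moduli space of $M$. The degree of $S\to Y\times Y$ is divisible by $\Tor(Y)$.
\end{lem}

\begin{proof}
Assume that this degree $d$ is non-zero. Set $F:=\C(S)$ and let $x,y\in Y(F)$ be the two evaluations. The generic point of $S$ gives a stable map $u:C\to Y_{\overline F}$ that is isomorphic to its Galois conjugates. These isomorphisms are unique up to $\Aut(u)$, so they induce a descent datum on $C/\Aut(u)$. We obtain a nodal curve of genus $0$ over $F$, with a morphism to $Y_F$ and two smooth $F$-points above $x$ and $y$.

The components and the nodes of the chain joining these two points are Galois-invariant. These components are thus isomorphic to $\bP^1_F$, and $x=y$ in $\CH_0(Y_F)$. Pushing forward gives $d(x-y)=0$ in $\CH_0(Y_{\C(Y\times Y)})$. It remains to specialize $y$ to a closed point.
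\end{proof}

Let $S$ be a smooth connected projective variety with a morphism to $T$, and let a finite group $\Gamma$ act over $S$ by automorphisms of the associated family of pointed stable maps. The normal cone of $S\times_TM$ in $S$ then lies in the invariant subbundle $V^\Gamma$. Intersect it with the zero section of $V^\Gamma$, and let $\xi\in\CH_*(S)_\Q$ be the push-forward of the result.

\begin{lem}
\label{lemsym}
If $\Gamma$ acts non-trivially on the generic fibre, then $h\cap\xi=0$.
\end{lem}

\begin{proof}
Divide the family of curves by $\Gamma$ and stabilize. This yields a second family of $2$-pointed stable maps to $G$. The two families factor through $Y$ over the same closed subscheme of $S$, and the bundle that \S\ref{parvir} attaches to the second one is $V^\Gamma$.

Let $\tau$ be the dual tree of the geometric generic fibre of the second family, and let $T_\tau$ be the smooth stack of stable maps to $G$ glued according to $\tau$. After replacing $S$ by an alteration, this family is induced by a morphism $S\to T_\tau$. For each non-contracted vertex $v$, let $m_v\geq1$ be the degree of the quotient map above the corresponding component.

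By \S\ref{parvir}~(b), the class $\xi$ is a sum of Gysin pull-backs of virtual classes of strata of stable maps to $Y$ of type $\tau$, with degrees $\beta_v$ such that $\sum m_v\beta_v=\beta$. By \S\ref{parvir}~(a), such a virtual class is zero unless $\kappa(\beta_v)\geq0$ for all $v$. In that case its dimension is
\[
2+\textstyle\sum_v\kappa(\beta_v)-\#\{\text{edges of }\tau\}\ \leq\ 2+\sum_vm_v\kappa(\beta_v)=6.
\]
It is killed by $h$ unless equality holds.

Equality forces $\tau$ to have a single vertex $v$, with $m_v=1$. The generic curve of the first family then has only one non-contracted component, and $\Gamma$ acts trivially on it. By stability, there is at most one other component, which carries one node and both marked points. So $\Gamma$ acts trivially, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{thdiv}}

\emph{Step 1: a model of $T$.}
A general stable map in any component of $T$ is an embedding, so $T$ has generically trivial stabilizers. Choose a projective birational morphism $T_1\to T$ on which $M$ becomes a Cartier divisor and $U$ acquires a filtration with invertible quotients. Let $\oT$ be a projective resolution of the coarse space of $T_1$, with a simple normal crossings divisor $\sum B_j$ whose complement is an open substack of $T\setminus M$.

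\'Etale locally on its coarse space, $T_1$ is the quotient of a scheme by a finite group. Let $n_j$ be the order of the monodromy of the resulting cover around $B_j$, and let $\wT\to\oT$ be the stack obtained by extracting an $n_j$-th root $\widetilde B_j$ of each $B_j$. By Abhyankar's lemma, we get a birational morphism $\wT\to T_1$. The group $\boldsymbol\mu_{n_j}$ acts faithfully on the stable maps parametrized by $\widetilde B_j$.

We identify $\CH^*(\wT)_\Q$ with $\CH^*(\oT)_\Q$. The inverse image of $M$ in $\wT$ is a Cartier divisor $\Delta$, which we view as a $\Q$-divisor supported on the $B_j$. The graded pieces of $U$ are given by $\Q$-divisors $A_1,\dots,A_\rho$. Set $A'_s:=A_s-\Delta$ and write
\[
A_s=\lfloor A_s\rfloor+\textstyle\sum_j\theta_{sj}B_j,\qquad
A'_s=\lfloor A'_s\rfloor+\sum_j\theta'_{sj}B_j,
\]
with $\theta_{sj},\theta'_{sj}\in[0,1)\cap\frac1{n_j}\Z$. The number $\theta_{sj}$ vanishes exactly when $\boldsymbol\mu_{n_j}$ acts trivially on $\sO(A_s)$ along $\widetilde B_j$, and likewise for $\theta'_{sj}$.

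The normal cone of $\Delta$ is $\sO(\Delta)|_\Delta$. Its embedding in $V$ is a nowhere vanishing section $\sigma$ of $V(-\Delta)$ on $\Delta$. The virtual pull-back of $[\wT]$ is the Euler class of $V/\sO(\Delta)$ on $\Delta$. Since $V$ and $U|_M$ have the same Chern classes, we find
\begin{equation}
\label{eqeuler}
\langle\pt,\pt\rangle_\beta=\deg h\cdot\Big(\prod_sA_s-\prod_sA'_s\Big).
\end{equation}

\emph{Step 2: relations along the strata.}
Let $J$ be a non-empty set of indices $j$ with $n_j>1$. Define
\[
e_J:=\prod_{j\in J}B_j\cdot\prod_{s\,:\ \theta_{sj}=0\ \forall j\in J}A_s,
\]
and define $e'_J$ in the same way from the $A'_s$ and the $\theta'_{sj}$. Let $\Gamma:=\prod_{j\in J}\boldsymbol\mu_{n_j}$. Up to the factor $|\Gamma|$, the classes $e_J$ and $e'_J$ are the Euler classes of $U^\Gamma$ and of $U(-\Delta)^\Gamma$ on the stratum $\widetilde B_J:=\bigcap_{j\in J}\widetilde B_j$. On $\widetilde B_J\cap\Delta$, these bundles have the same Chern classes as $V^\Gamma$ and $V(-\Delta)^\Gamma$.

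Call $J$ \emph{inner} if $B_j$ is a component of $\Delta$ for some $j\in J$. We claim that
\begin{align}
h\cdot e_J&=0, & e'_J&=0 &&\text{if $J$ is inner,}\label{rel1}\\
h\cdot e_J&=h\cdot e'_J, & \Delta\cdot e'_J&=0&&\text{otherwise.}\label{rel2}
\end{align}
The equalities on the right hold because $\sigma$ restricts to a nowhere vanishing section of $V(-\Delta)^\Gamma$ on $\widetilde B_J\cap\Delta$. For those on the left, apply Lemma \ref{lemsym} to a smooth projective alteration $S$ of each component of $\widetilde B_J$. If $J$ is inner, then $S$ maps to $M$ and $\xi$ is the Euler class of $U^\Gamma$. If not, then $S\times_TM$ is the Cartier divisor $\Delta|_S$, and $\xi$ is the difference of the Euler classes of $U^\Gamma$ and of $U^\Gamma(-\Delta)=U(-\Delta)^\Gamma$.

\emph{Step 3: rounding.}
Expand the product of the $\lfloor A_s\rfloor=A_s-\sum_j\theta_{sj}B_j$, and group the terms according to the set $J$ of indices $j$ that they involve. If $\theta_{sj}=0$ for all $j\in J$, the $s$-th factor of such a term must be $A_s$. Hence
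\[
\prod_s\lfloor A_s\rfloor=\prod_sA_s+\sum_Je_J\,P_J(A),\qquad
\prod_s\lfloor A'_s\rfloor=\prod_sA'_s+\sum_Je'_J\,P'_J(A').
\]
Here $P_J$ is a polynomial in $\rho$ variables whose coefficients are polynomials in the $B_j$. It depends only on the $\theta_{sj}$ with $j\in J$, and $P'_J$ depends in the same way on the $\theta'_{sj}$.

If $J$ is inner, both terms indexed by $J$ are killed by $h$, by \eqref{rel1}. If not, then $\theta_{sj}=\theta'_{sj}$ for $j\in J$. Thus $P_J=P'_J$, and $P_J(A)-P'_J(A')$ is a multiple of $\Delta$. By \eqref{rel2}, the two terms then have the same product with $h$. So \eqref{eqeuler} becomes
\[
\langle\pt,\pt\rangle_\beta=\deg h\cdot\Big(\prod_s\lfloor A_s\rfloor-\prod_s\lfloor A'_s\rfloor\Big).
\]

Each $\lfloor A_s\rfloor-\lfloor A'_s\rfloor$ is an integral divisor on the smooth variety $\oT$, with support in that of $\Delta$. The difference of products is therefore represented by an integral cycle on the support of $\Delta$, of dimension $6$. This support maps to the coarse space of $M$, and Lemma \ref{lemcoarse} concludes the proof.\qed

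\section{Blow-ups}
\label{secblow}

The aim of this section is to compare iterated blow-ups of a rational threefold over $k$ with iterated blow-ups of a complex threefold (Propositions \ref{propcont} and \ref{propapprox}).

\subsection{A recursion}
\label{parrec}

Let $Y$ be a threefold satisfying \eqref{hyp}, and use the notation of \S\ref{parloc}. Let $z\in N_1(Y)$ be the class of $Z$, let $g$ be its genus, and let $\nu:=\deg N=\kappa(z)+2g-2$. We identify classes on $Y$ with their pull-backs. Then $\wY$ satisfies \eqref{hyp}, one has $N_1(\wY)=N_1(Y)\oplus\Z f$ and $\kappa(\beta+af)=\kappa(\beta)+a$, and
\begin{equation}
\label{eqring}
E\cdot f=-\pt,\qquad E^2=-z+\nu f,\qquad E\cdot H=(H\cdot z)f\quad\text{for }H\in\Pic(Y).
\end{equation}
We compute the primary invariants $\langle\gamma\rangle_{\beta+af}$ of $\wY$. Here $\gamma=(\gamma_1,\dots,\gamma_n)$ satisfies \eqref{dim}, and each $\gamma_i$ is $\pt$, or $f$, or an element of $N_1(Y)$.

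\begin{lem}
\label{lemfibre}
If $\beta=0$, the only non-zero invariant is $\langle f\rangle_f=-1$.
\end{lem}

\begin{proof}
The stable maps lie in fibres of $E\to Z$. Classes of codimension $\geq2$ on $Y$ vanish on $E$, and $f|_E$ is a multiple of the pull-back of the class of a point of $Z$. So there is at most one insertion, equal to $f$, and \eqref{dim} gives $a=1$. Finally, $M_1(\wY,f)=E$ is unobstructed and $E\cdot f=-\pt$.
\end{proof}

Set $\varepsilon=1$ if $a=0$ and no $\gamma_i$ is $f$, and $\varepsilon=0$ otherwise.

\begin{lem}
\label{lempos}
If $\beta\neq0$ and $a\geq0$, then
\[
\langle\gamma\rangle^{\wY}_{\beta+af}=\varepsilon\,\langle\gamma\rangle^Y_\beta+\sum c\prod_vI_v(\beta_v+a_vf),
\]
where the $I_v$ are tautological integrals on $\wY$ for $L=\sO(-E)$. The sum runs over decompositions
\begin{equation}
\label{eqdec}
\beta+af=\textstyle\sum_v(\beta_v+a_vf)+mz+jf
\end{equation}
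with $m,j\geq0$, with $m=0$ if $g>0$, and with $\beta_v\neq\beta$ for all $v$; over decorated trees with at most $j$ edges; and over the monomials defining the $I_v$.

The coefficients $c$ are polynomials in $z$, in $\nu$ and in the structure constants of $A^*(Y)$ if $m=0$. If $m>0$, they are such polynomials for each fixed value of $\nu$. These polynomials do not otherwise depend on $Y$, on $Z$ or on the characteristic.
\end{lem}

\begin{proof}
Let $P$ be the exceptional divisor of $W$. Extend the $\gamma_i$ to equivariant classes on $W$: use pull-backs for those that come from $Y$, and the class of a fibre of $P\to Z$ for $f$. Their total codimension is $\kappa(\beta)+a+n$, whereas $M_n(W,\beta+af)$ has virtual dimension $\kappa(\beta)+2a+1+n$. As $a\geq0$, the equivariant integral vanishes.

We compute it by Lemma \ref{lemloc}. The maps to $Y_\infty$ contribute $-\varepsilon t^{-1}\langle\gamma\rangle^Y_\beta$, and the maps to $\wY$ contribute $t^{-1-a}\langle\gamma\rangle^{\wY}_{\beta+af}$. Any other tree gives a decomposition \eqref{eqdec}. In it, $v$ runs over the vertices mapping to $\wY$, the integer $m$ is the total degree of the vertices mapping to $Z$, and $j$ is the total degree of the edges.

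Expand the inverse Euler class of the virtual normal bundle in powers of $t$, and split all diagonals. A vertex $v$ yields tautological integrals on $\wY$. An edge yields intersection numbers on $E$, which are computed by \eqref{eqring}. A vertex mapping to $Z$ with degree $0$ yields a polynomial in $\nu$. A vertex mapping to $Z$ with positive degree occurs only if $Z\simeq\bP^1$. It yields an integral of $\psi$-classes, point classes and Chern classes of $\mathrm R\Gamma(C,u^*N)$. By Grothendieck--Riemann--Roch, this integral depends on $N$ only through $\nu$, and by \S\ref{parvir}~(c) it is independent of the characteristic.

It remains to show that a tree with at least one edge contributes $0$ if $\beta_v=\beta$ for some $v$. In such a tree, each branch attached to $v$ maps into a fibre of $P\to Z$, and $a_v<a$. Integrating over a branch produces insertions at $v$ of the form $\psi^b\,\mathrm{ev}^*\delta$, where $\delta$ is pushed forward from $E$. Thus $\codim\delta\geq1$.

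A branch contributes $0$ if it carries a class $\gamma_i$ coming from $Y$, or two classes $f$, for the reasons given in the proof of Lemma \ref{lemfibre}. If it carries one class $f$, then $\delta$ is supported on a fibre of $E\to Z$, and $\codim\delta\geq2$. Consequently, the sum of $\codim-1$ over all insertions at $v$ is at least $\kappa(\beta)+a$. This exceeds $\kappa(\beta)+a_v$, so the integral at $v$ vanishes.
\end{proof}

\begin{lem}
\label{lemneg}
Suppose that $\beta\neq0$ and $a<0$, and let $D\in\Pic(Y)\otimes\Q_\ell$. Set $b=1$ if some $\gamma_i$ is $f$, and $b=-a$ otherwise. Then $b\,(D\cdot\beta)^2\langle\gamma\rangle_{\beta+af}$ is a linear combination of
\begin{enumerate}[(i)]
\item primary invariants of degree $\beta+(a+1)f$, and
\item products of two primary invariants, of degrees $\beta_1+a_1f$ and $\beta_2+a_2f$ adding up to $\beta+(a+1)f$, with $\beta_1,\beta_2\neq0$.
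\end{enumerate}
The coefficients are universal polynomials in $D$, in the degrees and in the structure constants of $A^*(\wY)$.
\end{lem}

\begin{proof}
We use a WDVV equation in degree $\beta+(a+1)f$. If $\gamma=(f,\gamma')$, take the one comparing $(E,f\,|\,D,D)$ with $(E,D\,|\,f,D)$, with additional insertions $\gamma'$. If no $\gamma_i$ is $f$, compare $(E,E\,|\,D,D)$ with $(E,D\,|\,E,D)$, with additional insertions $\gamma$.

After applying the divisor equation, all terms are of the form (i) or (ii), except those in which one factor has degree a positive multiple of $f$. This factor cannot contain $D$, because $D\cdot f=0$. The classes dual to $E$ and $f$ are $-f$ and $-E$. By Lemma \ref{lemfibre}, just one such term remains. In the two cases it is, respectively,
\begin{gather*}
\langle E,f,E\rangle_f\,\langle-f,D,D,\gamma'\rangle_{\beta+af}=(D\cdot\beta)^2\langle\gamma\rangle_{\beta+af},\\
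\langle E,E,f\rangle_f\,\langle-E,D,D,\gamma\rangle_{\beta+af}=-a\,(D\cdot\beta)^2\langle\gamma\rangle_{\beta+af}.\qedhere
\end{gather*}
\end{proof}

\subsection{Towers}
\label{partowers}

For the rest of this section, $X$ is a rational threefold over $k$, and $X'$ is a complex threefold deformation equivalent to the geometric generic fibre of a lift of $X$.

Very free curves on $X$ deform to the generic fibre, so the latter and $X'$ are rationally connected \cite[IV.3]{Kollar}. One has $H^1(X,\sO_X)=H^2(X,\sO_X)=0$ by \cite{CR}, so line bundles on $X$ lift uniquely. We may thus identify $\Pic(X)$ with $\Pic(X')$, compatibly with intersection numbers, with canonical classes and, by \S\ref{parvir}~(c), with Gromov--Witten invariants. As their Betti numbers agree, both threefolds satisfy \eqref{hyp}. Write $\Lambda_0:=N_1(X)=N_1(X')$.

A \emph{tower} is a sequence $Y_r\to\dots\to Y_0$, where $Y_0$ is $X$ or $X'$, and where $Y_i$ is the blow-up of $Y_{i-1}$ along a smooth connected curve $Z_i$. The group $N_1(Y_i)$ is
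\[
\Lambda_i:=\Lambda_0\oplus\Z f_1\oplus\dots\oplus\Z f_i.
\]
Neither this group, nor the linear form $\kappa$ on it, nor the vector space $A^*(Y_i)$ depends on the tower. Let $z_i\in\Lambda_{i-1}$ and $g_i$ be the class and the genus of $Z_i$, and set $I:=\{i\,|\,g_i=0\}$. The \emph{type} of the tower consists of $r$, of the $g_i$, and of the integers $\kappa(z_i)$ for $i\in I$.

Fix a type. Let $\sZ\subset\prod_i\Lambda_{i-1}$ be the set of the tuples $\mathbf z=(z_i)$ that arise from towers of this type, over either $X$ or $X'$. We give it the $\ell$-adic topology. By \eqref{eqring}, the structure constants of $A^*(Y_i)$ are polynomials in $\mathbf z$.

The class of a rational centre appears in Lemma \ref{lempos} both in the coefficients and in the degrees. To separate these two roles, we record the integers $m$ independently. Let $S_0\subset\Lambda_0$ be the monoid generated by the degrees of the non-zero primary invariants of $X$. Its elements are effective on $X$ and on $X'$. Inductively, let $S_i$ be the monoid of triples $\lambda=(\mu,m,a)\in S_{i-1}\times\N\times\Z$ such that $m=0$ if $i\notin I$ and
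\[
\kappa(\lambda):=\kappa(\mu)+m\kappa(z_i)+a\geq0.
\]
It depends only on the type. For $\mathbf z\in\sZ$, define an additive map $S_i\to\Lambda_i$ by
\[
\lambda(\mathbf z):=\mu(\mathbf z)+mz_i+af_i,
\]
starting from the inclusion $S_0\subset\Lambda_0$.

\begin{lem}
\label{lemample}
For any tower of the given type, there are ample divisors $H_i$ on $Y_i$ such that $\lambda\mapsto H_i\cdot\lambda(\mathbf z)$ is positive on $S_i\setminus\{0\}$ and has finite fibres.
\end{lem}

\begin{proof}
Let $H_0$ be any ample divisor. Take $H_i=cH_{i-1}-K_{Y_i}$, which is ample for $c\gg0$. Then $H_i\cdot\lambda(\mathbf z)=c\,H_{i-1}\cdot\mu(\mathbf z)+cm\,H_{i-1}\cdot z_i+\kappa(\lambda)$. The three summands are non-negative and control $\mu$, $m$ and then $a$.
\end{proof}

In particular, an element of $S_i$ has only finitely many decompositions into non-zero elements, and $\lambda(\mathbf z)\neq0$ if $\lambda\neq0$.

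\begin{prop}
\label{propcont}
Let $\gamma$ be a list of elements of $\Lambda_i\cup\{\pt\}$. There are continuous functions $x_{\gamma,\lambda}:\sZ\to\Q_\ell$, for $\lambda\in S_i\setminus\{0\}$, such that
\begin{equation}
\label{eqcont}
\langle\gamma\rangle^{Y_i}_\beta=\sum_{\lambda(\mathbf z)=\beta}x_{\gamma,\lambda}(\mathbf z)
\end{equation}
for all towers of the given type and all non-zero $\beta\in\Lambda_i$.
\end{prop}

\begin{proof}
For $i=0$, take constant functions. Assume that $i>0$ and that the functions have been constructed for $i-1$. By multilinearity, we may take $\gamma$ as in \S\ref{parrec}. Choose once and for all $\Q_\ell$-valued linear forms $D$ on $\Lambda_{i-1}$ and on $\Lambda_i$ that vanish only at $0$.

Lemmas \ref{lemfibre}, \ref{lempos} and \ref{lemneg}, combined with Lemma \ref{lemprimary}, give one equation for each primary invariant of $Y_i$. In degree $\beta+af_i$, it expresses this invariant in terms of the invariants of $Y_{i-1}$ and of those of $Y_i$ in degrees $\beta'+a'f_i$ such that
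\begin{equation}
\label{eqorder}
H_{i-1}\cdot\beta'<H_{i-1}\cdot\beta,\qquad\text{or}\qquad\beta'=\beta\ \text{ and }\ a<a'\leq0.
\end{equation}

We define $x_{\gamma,\lambda}$ by the same equations, with degrees in $S_i$. Precisely, we set $x_{\gamma,\lambda}=0$ unless $\kappa(\lambda)$ is the value prescribed by \eqref{dim}. Otherwise, we make the following substitutions.
\begin{itemize}
\item A degree $\beta+af_i$ becomes a triple $(\mu,m,a)\in S_i$. The pair $(\mu,m)$ plays the role of $\beta$ in conditions such as $\beta\neq0$ or $\beta_v\neq\beta$.
\item In decompositions of degrees, $z_i$ becomes $(0,1,0)$ and $f_i$ becomes $(0,0,1)$.
\item The invariant $\langle\gamma\rangle^{Y_{i-1}}_\beta$ becomes $x_{\gamma,\mu}$ if $m=0$, and $0$ if $m>0$.
\item Coefficients are evaluated at $\mathbf z$ and at the images in $\Lambda_i$ of the degrees.
\end{itemize}

This recursion terminates: each step either replaces $(\mu,m)$ by a proper summand, or increases a negative $a$ by one. Each sum in it is finite. Indeed, since $\kappa\geq0$ on $S_i$, applying $\kappa$ to \eqref{eqdec} bounds $j$ and the $\kappa(\beta_v+a_vf_i)$, hence the trees and the degrees of the relevant monomials.

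The index sets of these sums do not depend on $\mathbf z$. The coefficients are polynomials in $\mathbf z$ and in inverses of numbers $D\cdot\lambda'(\mathbf z)$ or $D\cdot(\mu(\mathbf z)+mz_i)$. Here we use that the type fixes $\nu$ when $Z_i$ is rational. The inverted numbers vanish nowhere on $\sZ$, by Lemma \ref{lemample}. So $x_{\gamma,\lambda}$ is continuous.

Now fix a tower. The map $\lambda\mapsto\lambda(\mathbf z)$ is additive and preserves $a$ and $\kappa$. Moreover, $\mu(\mathbf z)+mz_i$ has positive $H_{i-1}$-degree unless $(\mu,m)=0$. It follows that a summand of $(\mu,m)$ is zero, or is all of $(\mu,m)$, if and only if the same holds for the images in $\Lambda_{i-1}$. Summing the defining equations over the fibres of $\lambda\mapsto\lambda(\mathbf z)$ therefore shows that the right-hand side of \eqref{eqcont} satisfies the original equations. The two sides of \eqref{eqcont} agree by induction along \eqref{eqorder}.
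\end{proof}

\subsection{Approximation}

We now produce enough towers over $X'$.

\begin{lem}
\label{lemcurves}
Let $Y$ be a rationally connected complex threefold. Fix $z\in N_1(Y)$ and integers $g\geq0$ and $q\geq1$. There is a smooth connected curve $Z\subset Y$ of genus $g$ whose class is congruent to $z$ modulo $q$. One may require that:
\begin{enumerate}[(i)]
\item $\kappa([Z])$ and the degree of $Z$ for a given big and nef divisor be arbitrarily large;
\item $Z$ meet a given smooth curve $B$ exactly at given points $y_1,\dots,y_n$, without being tangent to it.
\end{enumerate}
\end{lem}

\begin{proof}
The group $N_1(Y)$ is generated by classes of curves \cite{VoisinIHC}, hence by classes of rational curves \cite{TZ}. A rational curve with enough very free curves attached deforms to a very free curve. So very free curves generate $N_1(Y)$, and $z$ is congruent modulo $q$ to a sum of their classes.

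Form a comb whose handle is a curve $C$ of genus $g$, contracted to a general point $y_0$. As teeth, take the following very free curves through $y_0$:
\begin{itemize}
\item curves whose classes add up to $z$ modulo $q$;
\item $q$ curves of one class, one of which passes through $y_1,\dots,y_n$ and has sufficiently positive normal bundle \cite[IV.3.9]{Kollar};
\item a large multiple of $q$ further curves of one class, attached at general points of $C$ with general tangent directions.
\end{itemize}
By \cite[\S2]{GHS}, applied to its graph in $C\times Y$, this comb deforms to a morphism $u:C\to Y$ sending points $p_j$ to the $y_j$, such that $H^1(C,u^*T_Y(-\sum p_j-p-p'))=0$ for all $p,p'\in C$. A general deformation of $u$ fixing the $p_j$ is an embedding that satisfies (ii) (see \cite[II.3.7, II.3.14]{Kollar}). Increasing the number of teeth gives (i).
\end{proof}

Unwinding its definition, an element $\lambda\in S_r$ consists of a class $\beta_0\in S_0$, of integers $a_1,\dots,a_r$, and of a vector $m(\lambda)=(m_i)\in\N^I$. We order $\N^I$ by comparing the last coordinate in which two vectors differ. This is a well-ordering.

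\begin{prop}
\label{propapprox}
Assume that all elements of $I$ are even. Let $\mathbf z\in\sZ$, $\lambda\in S_r$ and $q\geq1$. There is a tower over $X'$ of the given type whose classes $\mathbf z'$ satisfy:
\begin{enumerate}[(i)]
\item $\mathbf z'\equiv\mathbf z$ modulo $q$;
\item if $\lambda'\in S_r\setminus\{\lambda\}$ and $\lambda'(\mathbf z')=\lambda(\mathbf z')$, then $m(\lambda')<m(\lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be an ample divisor on $X'$. We construct the centres $Z'_i\subset Y'_{i-1}$ successively, in such a way that (i) holds and that
\begin{equation}
\label{eqhuge}
H\cdot z'_i>H\cdot\beta_0+\sum_{j\in I,\ j<i}m_j\,H\cdot z'_j\qquad\text{for all }i\in I.
\end{equation}
If neither $i$ nor $i+1$ is in $I$, Lemma \ref{lemcurves} provides $Z'_i$ directly.

For $i\in I$, we construct $Z'_{i-1}$ and $Z'_i$ together; note that $i-1\notin I$. Write $z_i=\bar z+af_{i-1}$ with $\bar z\in\Lambda_{i-2}$. Choose a smooth rational curve $B\subset Y'_{i-2}$ of class congruent to $\bar z$, such that $n:=\kappa([B])-\kappa(z_i)$ is positive and $H\cdot B$ exceeds the right-hand side of \eqref{eqhuge}. Then $n\equiv-a$ modulo $q$.

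Next choose $Z'_{i-1}\subset Y'_{i-2}$ of genus $g_{i-1}$ and of class congruent to $z_{i-1}$, meeting $B$ at exactly $n$ points without tangency. Let $Z'_i$ be the strict transform of $B$. Its class $z'_i=[B]-nf_{i-1}$ is congruent to $z_i$, and $\kappa(z'_i)=\kappa(z_i)$, as the type requires.

To check (ii), let $\beta'_0$ and $m'_j$ be the components of $\lambda'$. Intersecting with $H$ gives
\[
H\cdot\beta'_0+\textstyle\sum_jm'_j\,H\cdot z'_j=H\cdot\beta_0+\sum_jm_j\,H\cdot z'_j.
\]
As $H\cdot\beta'_0\geq0$, the inequalities \eqref{eqhuge} rule out $m(\lambda')>m(\lambda)$. If $m(\lambda')=m(\lambda)$, then $\lambda'(\mathbf z')=\lambda(\mathbf z')$ forces $\lambda'=\lambda$.
\end{proof}

\section{Rationality}
\label{secrat}

We now combine Sections \ref{secdiv} and \ref{secblow}, and apply the result to Fano threefolds.

\subsection{Lifts of rational threefolds}

\begin{lem}
\label{lemres}
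Let $X$ be a rational threefold over $k$. There is a tower $Y_r\to\dots\to Y_0=X$, with $g_i>0$ for all odd $i$, and a class $\beta\in N_1(Y_r)$ such that $\langle\pt,\pt\rangle_\beta=1$.
\end{lem}

\begin{proof}
By the resolution theorems of Abhyankar and of Cossart and Piltant, in the form of \cite[Proposition 3.3]{BW}, there is a sequence $X_s\to\dots\to X_0=X$ of blow-ups of points and of smooth connected curves such that $X_s$ has a birational morphism to $\bP^3$. We replace each step $X_{j+1}\to X_j$, in turn, by two blow-ups of curves.

Suppose that its centre is a curve. A general complete intersection curve $B\subset X_j$ of large degree is smooth of positive genus, and lies in the open set over which $X_s\to X_j$ is an isomorphism. We blow up $B$ first, and then the original centres.

Suppose that its centre is a point $x$, with exceptional divisor $E$. Let $H$ be sufficiently ample on $X_j$, and let $B'\subset X_{j+1}$ be the intersection of two general members of $|H-E|$. It lies in the open set over which $X_s\to X_{j+1}$ is an isomorphism. As $B'\cdot E=1$, its image $B\subset X_j$ is a smooth curve through $x$, of positive genus. Blowing up $x$ and then $B'$ is the same as blowing up $B$ and then the fibre over $x$: both give the blow-up of the product of the ideals of $x$ and of $B$. We use the second description, followed by the remaining original centres.

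The resulting $Y_r$ dominates $X_s$, so it has a birational morphism to $\bP^3$. The inverse of this morphism is defined along a general line. Let $\beta$ be the class of the inverse image of such a line.

A stable map of class $\beta$ through two general points has degree $1$ over $\bP^3$, so it contains the line through these points. No curve contracted in $\bP^3$ meets this line, so there is no other component. The moduli space is unobstructed and the evaluation map is \'etale at this point, as they are for $\bP^3$. Hence $\langle\pt,\pt\rangle_\beta=1$.
\end{proof}

\begin{thm}
\label{thlift}
Let $X$ be a rational threefold over $k$, and let $X'$ be a complex threefold deformation equivalent to the geometric generic fibre of a lift of $X$. Then $\Tor(X')=1$.
\end{thm}

\begin{proof}
Fix a prime $\ell$, and consider the type of the tower given by Lemma \ref{lemres}. Let $x_\lambda$ be the functions of Proposition \ref{propcont} for $i=r$ and $\gamma=(\pt,\pt)$. We claim that all of them take their values in $\Tor(X')\,\Z_\ell$.

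We argue by induction on $m(\lambda)$ in the well-ordered set $\N^I$. Let $\mathbf z\in\sZ$, and let $\mathbf z'$ be given by Proposition \ref{propapprox} for $q=\ell^n$. The top of the corresponding tower is birational to $X'$, so its torsion order is $\Tor(X')$. Theorem \ref{thdiv} and \eqref{eqcont} give
\[
\sum_{\lambda'(\mathbf z')=\lambda(\mathbf z')}x_{\lambda'}(\mathbf z')\in\Tor(X')\,\Z.
\]
By Proposition \ref{propapprox}~(ii), the induction hypothesis applies to all terms with $\lambda'\neq\lambda$. Thus $x_\lambda(\mathbf z')\in\Tor(X')\,\Z_\ell$. As $n$ grows, $\mathbf z'$ tends to $\mathbf z$, and the claim follows from the continuity of $x_\lambda$.

Applying \eqref{eqcont} to the tower and the class of Lemma \ref{lemres}, we get $1\in\Tor(X')\,\Z_\ell$. So no prime divides $\Tor(X')$.
\end{proof}

\subsection{Specialization}

The other implication in Theorem \ref{A} is more elementary. We follow the argument of de Fernex and Fusi \cite{dFF}, using $R$-equivalence in place of their hypothesis of separable rational connectedness.

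\begin{prop}
\label{propspec}
Let $\sX$ be a lift of a threefold $X$ over $k$. If the geometric generic fibre of $\sX$ is rational, so is $X$.
\end{prop}

\begin{proof}
After a finite extension of the base, the generic fibre is rational. By Matsusaka's theorem \cite[IV.1.6]{Kollar}, the variety $X$ is birational to $S\times\bP^1$ for a smooth projective surface $S$.

Let $F:=k(X)$ be the residue field of the local ring of $\sX$ along $X$. The generic point and any closed point of $X$ lift to points of $\sX$ over this discrete valuation ring. These lifts are $R$-equivalent on the generic fibre, because the set of $R$-equivalence classes is a birational invariant of smooth proper varieties over any field \cite[\S6.6]{KS}. Since $R$-equivalence specializes \cite{KollarSpec}, the two points are $R$-equivalent on $X_F$. By \cite{KS} again, the generic point of $S$ is $R$-equivalent over $F$ to a closed point.

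It follows that the Albanese variety of $S$ is trivial. It also follows that there is a non-constant morphism $u:\bP^1_F\to S_F$ sending an $F$-point to the generic point. By L\"uroth's theorem, we may take $u$ birational onto its image, so that $du\neq0$. As $F/k(S)$ is separable, $u^*T_S$ is generically generated by global sections. Hence $\deg u^*T_S\geq2$. The surface $S$ is thus covered by $K_S$-negative curves, so it is ruled. Having trivial Albanese variety, it is rational.
\end{proof}

\subsection{Fano threefolds}

\begin{thm}
\label{thfano}
A Fano threefold $X$ over $k$ is irrational if and only if it belongs to one of the families \eqref{list}.
\end{thm}

\begin{proof}
By \cite{KT}, the threefold $X$ has a lift, whose geometric generic fibre is a Fano threefold. If the latter is not in one of the families \eqref{list}, it is rational (see \cite[Chapter 12]{IP}, \cite[\S2]{HT}), and so is $X$ by Proposition \ref{propspec}.

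For the converse, by Theorem \ref{thlift}, it suffices to know that each family in \eqref{list} has a complex member with no integral decomposition of the diagonal. For the families $1.1$--$1.5$, $1.11$, $1.12$, $2.2$, $2.6$, $2.8$ and $3.1$, a very general member has none: this is what is established in the proof of \cite[Theorem 1]{HT}. For the family $1.13$ of cubic threefolds, the same is proved in \cite{EGFS}.

The other five cases follow by birational invariance. Every member of $1.11$ (resp.\ $1.12$) has a blow-up in $2.1$ (resp.\ $2.3$). Every smooth cubic threefold has blow-ups in $2.5$ and in $2.11$, and a general one is birational to a member of $1.7$ (see \cite{IlMa}).
\end{proof}

\begin{rems}
(i) Rationality is preserved by field extensions, so the irrationality assertion of Theorem \ref{thfano} holds over all fields of characteristic $p$.

(ii) The proof of irrationality never uses that $p>0$. It therefore also applies to all smooth complex members of the families \eqref{list}, without recourse to weak factorization.

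(iii) Theorem \ref{thfano} makes no claim about stable rationality. The dimension count in Lemma \ref{lemsym} is specific to threefolds.
\end{rems}

\end{document}
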